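# Convergence of the Two-Dimensional Lattice Abelian–Higgs Measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** He proved that the renormalized Coulomb-gauge lattice Abelian–Higgs measures in two dimensions are tight. We prove that, for every quartic coupling and all but countably many masses, they converge as the spacing tends to zero and the volume to infinity, at arbitrary relative speeds. Tightness holds at every mass, with arbitrarily small weights. The curvature of the limit satisfies the Osterwalder–Schrader axioms, including clustering. The proof alternates two comparisons with polynomial rates. One changes the spacing and is perturbative. The other changes the volume and uses correlation inequalities averaged over the mass.

## 1. Introduction

The Abelian–Higgs model couples a gauge field $A:\mathbb R^2\to\mathbb R^2$, with curvature $F$, to a Higgs field $\phi:\mathbb R^2\to\mathbb C$. A rigorous version of its Euclidean measure needs two cutoffs and a choice of gauge. We use those of He [He26].

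Call $(M,\varepsilon)$ *admissible* if $M\ge1$, $0<\varepsilon<1$ and $2\pi M/\varepsilon$ is an odd integer. Only admissible pairs are considered. Put
$$\Lambda=\varepsilon\mathbb Z^2/2\pi M\mathbb Z^2,\qquad \ell=1+\log(1/\varepsilon).$$
Fix a nonnegative $\chi\in C_c^\infty((-1,1)^2)$ that is positive on $[-\frac12,\frac12]^2$. Let $\chi_\varepsilon$ be its restriction to the lattice, normalized to have integral one, and put $\bar A=\int\chi_\varepsilon A$. For $\lambda>0$ and $m\in\mathbb R$ define
$$\mu^m_{M,\varepsilon}(dA,d\phi)\propto\exp\Big(-\int_\Lambda\tfrac12F^2+\tfrac12|D_A\phi|^2+U(|\phi|^2)\Big)\,dA\,d\phi\tag{1.1}$$
on the slice $\operatorname{div}A=0$, $\bar A\in[0,M^{-1})^2$, where
$$U(s)=\frac\lambda4s^2+\frac{m_\varepsilon}2s,\qquad m_\varepsilon=m-\frac{1+4\lambda}{2\pi}\,\ell .$$
We call $m$ the mass. The measure $\mu^{\rm YMH}_{M,\varepsilon}$ of [He26] is (1.1) with $\lambda=1$ and a mass $m^\chi_{M,\varepsilon}$ determined by $\chi$.

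Let $\mathcal E^\varepsilon$ be the smooth extension operator of [MP19, §2.4], which is also used in [He26]. With $\rho(x)=\langle x\rangle^{-4}$, set
$$\mathcal X_\kappa=\mathcal C^{-\kappa}(\rho^\kappa;\mathbb R^2)\times\mathcal C^{-\kappa}(\rho^\kappa;\mathbb C).$$
The main theorem of [He26] is the tightness of $\mathcal E^\varepsilon_\#\mu^{\rm YMH}_{M,\varepsilon}$ in $\mathcal C^{-\nu}(\rho^{1+\nu})\times\mathcal C^{-\nu}(\rho^{2+\nu})$, for small $\nu>0$. Uniqueness of the limit is left open there. Our main result is proved in Section 6.

**Theorem 1.1.** *Let $\lambda>0$. There is an at most countable set $\mathcal M_\lambda\subset\mathbb R$, independent of $\chi$, such that the following holds for every $\kappa>0$.*

1. *The measures $\mathcal E^\varepsilon_\#\mu^m_{M,\varepsilon}$, with $m$ in any bounded interval, are tight on $\mathcal X_\kappa$.*
2. *For $m\notin\mathcal M_\lambda$ there is a probability measure $\mu^m$ such that $\mathcal E^{\varepsilon_n}_\#\mu^{m_n}_{M_n,\varepsilon_n}\to\mu^m$ weakly on $\mathcal X_\kappa$ whenever $M_n\to\infty$, $\varepsilon_n\to0$ and $m_n\to m$.*
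3. *For $m\in\mathcal M_\lambda$, assertion 2 is false. The one-sided limits $\mu^{m+}$ and $\mu^{m-}$ exist and differ, and each is the limit along some such sequence.*

**Corollary 1.2.** *The family $\mathcal E^\varepsilon_\#\mu^{\rm YMH}_{M,\varepsilon}$ is tight on every $\mathcal X_\kappa$. As $M\to\infty$ and $\varepsilon\to0$, the mass $m^\chi_{M,\varepsilon}$ tends to a number $m^\chi$, and the whole family converges unless $m^\chi\in\mathcal M_1$. Moreover $m^{\chi(\cdot/s)}=m^\chi-\frac1{2\pi}\log s$. Hence convergence holds for all but countably many of the allowed dilates of any $\chi$.*

**Theorem 1.3.** *Let $m\notin\mathcal M_\lambda$. Under $\mu^m$, the pseudoscalar field $F=\operatorname{curl}A$ is Euclidean invariant, reflection positive and mixing under translations. It satisfies $\mu^m(e^{F(g)})\le e^{\|g\|_2^2/2}$ for real test functions $g$.*

### 1.1. Comparison of lattice measures

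On $\varepsilon\mathbb Z^2$ define
$$\tilde A=A-\bar A,\qquad\tilde\phi(x)=e^{i\bar A\cdot x}\phi(x).$$
These fields differ little from $(A,\phi)$ when $M$ is large. Fix $R\ge2$ and $h\in C_c^\infty(B_R;\mathbb R^2)$. For $q\ge0$ and probability densities $f_i,f_i'\in L^2(B_R)$, put
$$X=e^{i\tilde A(h)}\prod_{i=1}^q\overline{\tilde\phi(f_i)}\,\tilde\phi(f_i'),\qquad S_{M,\varepsilon}(m)=\mu^m_{M,\varepsilon}(X).\tag{1.2}$$
Let $I$ be a bounded interval of masses.

**Theorem 1.4** (Ultraviolet and infrared steps). *There are absolute constants $\delta,\theta>0$, and constants $c,C>0$ depending on $\lambda,\chi,I,R,h$, with the following property. Suppose that $q\le c\sqrt\ell$ and $\|f_i\|_2,\|f_i'\|_2\le\varepsilon^{-\delta}$. Then*
$$\sup_I|S_{M,\varepsilon}-S_{M,\varepsilon'}|\le C\varepsilon^\theta\qquad\text{if }M\le\varepsilon^{-\delta},\ \varepsilon'\le\varepsilon,\tag{1.3}$$
$$\int_I|S_{M,\varepsilon}-S_{M',\varepsilon}|\,dm\le C\varepsilon^\theta\qquad\text{if }M,M'\ge\varepsilon^{-\delta/2}.\tag{1.4}$$

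The two ranges of $M$ overlap, so the steps can be alternated. This gives convergence in $L^1(dm)$. Since $S_{M,\varepsilon}$ is monotone in $m$, it also gives convergence outside a countable set.

### 1.2. Main difficulties and proof strategy

**The ultraviolet step.** We realize two lattices on one Gaussian space. After removing a constant, their actions differ by a positive power of $\varepsilon$, except on an event of stretched-exponentially small probability. The gain is polynomial, so losses of powers of $M$ and $\ell$ are harmless.

**The infrared step.** We compare the torus with a Dirichlet box. Convexity of the pressure shows that, for most $m$, the two models have nearly the same mean of $|\phi|^2$. The difficulty is to deduce that all their correlations nearly agree. On a fixed lattice this follows from finite-energy arguments, but their constants diverge too fast as $\varepsilon\to0$.

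We expand the mean of $|\phi|^2$ in random walks of short but mesoscopic duration. The terms are almost ordered, so most short Wilson lines nearly agree in the two models. An inequality of Ginibre type then joins short lines into long lines, loops and smeared curvatures. The losses are only a small power of $\varepsilon$.

### 1.3. Relation to earlier work

Brydges, Fröhlich and Seiler [BFS] and King [Kin86] constructed gauge-invariant observables of the model on the plane by removing the cutoffs in a prescribed way. Clustering was not obtained in those works. On a fixed torus, [BCCKM26] proved convergence of continuum regularizations of the gauge-fixed measure, and [BC24, BCHZ26] treat the Langevin dynamics. A fixed-volume ultraviolet limit is therefore not new. What is new here is the unrestricted joint limit of the gauge-fixed fields on the plane, and clustering at all couplings outside a countable set of masses.

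The duplicated-variable method is due to Ginibre [Gin70], and was applied to this model in [BFS]. Combining such inequalities with convexity of the pressure, to get uniqueness on a fixed lattice, goes back to Lebowitz [Leb77], Messager, Miracle-Solé and Pfister [MMP78], and Pfister [Pfi82]. Inequality (3.2) below is a variant of theirs.

We also use the random-walk formula of [BFSp82], the Gaussian domination of [CC24], Dirichlet conditioning as in [GRS75], and Nelson's hypercontractivity argument [Nel66]. The halving argument for bridges follows [He26]. The tightness theorem of [He26] is not used.

### 1.4. Discussion and future directions

We do not prove convergence at every mass. The set $\mathcal M_\lambda$ consists of the masses at which the limit jumps. The Coleman–Weinberg heuristic suggests that it is nonempty for small $\lambda$. We cannot decide whether $\mathcal M_1$ is empty, so for one prescribed $\chi$ the convergence in Corollary 1.2 requires $m^\chi\notin\mathcal M_1$. The tightness assertion has no exceptions.

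## 2. Preliminaries

### 2.1. Notation

Lattice integrals are $\varepsilon^2\sum$, and $\|\cdot\|$ is the $L^2$ norm or the operator norm. With $D_j$ the forward difference,
$$F=\operatorname{curl}A=D_1A_2-D_2A_1,\qquad D_{A,j}\phi(x)=\frac{e^{i\varepsilon A_j(x)}\phi(x+\varepsilon\mathbf e_j)-\phi(x)}\varepsilon,\qquad\mathcal L_A=D_A^*D_A .$$
Fields on $\Lambda$ are extended periodically. A test function on $\mathbb R^2$ acts through its averages over the cells $x+[0,\varepsilon)^2$.

For a lattice path $\omega$, $A(\omega)$ is the line integral. The *segment* $[x,y]$ runs from $x$ to $y$, first horizontally and then vertically. If $\omega$ is a planar path from $x$ to $y$, then $n_\omega$ is the winding number of the loop $\omega-[x,y]$. Thus $A(\omega)=A([x,y])+F(n_\omega)$. We use the isoperimetric inequality $\|g\|\le C\|Dg\|_1$ for summable $g$ on $\varepsilon\mathbb Z^2$.

Unless indicated, constants depend only on $\lambda,\chi,I,R,h$. In particular $|m_\varepsilon|\le C\ell$.

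### 2.2. Random walks

Under $\mathbb P_x$, the walk $\omega$ jumps to each neighbor at rate $\varepsilon^{-2}$. Then $e^{-t\mathcal L_A}f(x)=\mathbb E_x[e^{iA(\omega)}f(\omega_t)]$. The occupation density of a path of duration $t$ is
$$T_\omega(z)=\varepsilon^{-2}\int_0^t1_{\omega_s=z}\,ds .$$
Let $p_t$ and $p_t^\Lambda$ be the transition densities on the plane and on the torus, and put $\bar p_t=(t+\varepsilon^2)^{-1}$. The following bounds are standard:
$$p_t\le C\bar p_t,\qquad p_t^\Lambda\le C(1+\bar p_t),\qquad p_t(z)\ge c\bar p_t\ \ (|z|\le\sqrt t),$$
$$\|Dp_t\|_1\le Ct^{-1/2},\qquad\|Dp_t\|_\infty\le Ct^{-3/2},$$
$$\int_0^sp_t(0)\,dt=\frac1{4\pi}\log\frac s{\varepsilon^2}+c_0+O(\varepsilon^2/s)\qquad(s\ge\varepsilon^2).\tag{2.1}$$

If $Z\ge0$ depends on the first half of the path, the Markov property gives the *halving bound*
$$\varepsilon^{-2}\mathbb E_x[Z;\omega_t=y]\le(\sup p_{t/2})\,\mathbb E_xZ .$$
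The same holds on the torus and, by time reversal, for the second half.

**Lemma 2.1.** *Let $0<t\le2$ and $|x-y|\le\sqrt t$. Let $\mathbb E$ refer to the planar bridge from $x$ to $y$ in time $t$.*

1. *If $\operatorname{div}v=0$ and $|v|\le1$, then $\mathbb E|v(\omega)|^2\le Ct$. Both $\mathbb E|v(\omega)|^4$ and $\mathbb E\sup_s|\omega_s-x|^4$ are at most $Ct(t+\varepsilon^2)$.*
2. *$\mathbb E|\hat n_\omega(p)|^2\le Ct\min(t+\varepsilon^2,|p|^{-2})$ for $p\in[-\pi/\varepsilon,\pi/\varepsilon]^2$.*
3. *For $G=n_\omega$ or $G=T_\omega$, we have $\mathbb E\|G\|^2\le Ct\ell$. If $t\ge\varepsilon^2$, then also $\|\mathbb EG\|^2\le Ct$.*

*Proof.* By halving, each half of the bridge has a bounded density with respect to a free walk. Along the free walk, the line integral of a divergence-free field is a martingale. Part 1 follows from Burkholder's inequality.

The field $v_p=\operatorname{curl}^*\mathcal L_0^{-1}e^{-ip\cdot z}$ is divergence-free, and its integral around $\omega-[x,y]$ is $\hat n_\omega(p)$. It satisfies $|v_p|\le C/|p|$ and $|v_p(z)-v_p(x)|\le C|z-x|$. The martingale isometry, applied to $v_p$ and to $v_p-v_p(x)$, gives part 2.

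Plancherel's theorem now bounds $\mathbb E\|n_\omega\|^2$. For the free walk, $\mathbb E_x\|T_\omega\|^2=2\int_0^t(t-s)p_s(0)\,ds\le Ct\ell$. Also
$$\mathbb ET_\omega\le C\int_0^{t/2}\big(p_s(\cdot-x)+p_s(\cdot-y)\big)\,ds,\qquad\|p_s\|\le Cs^{-1/2},$$
which bounds $\|\mathbb ET_\omega\|$. Finally, the mean current of the bridge is
$$\frac1{p_t(x-y)}\int_0^t\big[p_s(\cdot-x)\,Dp_{t-s}(\cdot-y)-p_{t-s}(\cdot-y)\,Dp_s(\cdot-x)\big]\,ds .$$
In each product, estimate the kernel with the smaller time in $L^1$ and the other in $L^\infty$. The current then has $L^1$ norm at most $C\sqrt t$. So $\|D\,\mathbb En_\omega\|_1\le C\sqrt t$, and the isoperimetric inequality applies. ∎

Define the measure of torus loops rooted at $x$ by
$$\nu_x=\int_0^\infty\frac{dt}t\,e^{-t}\varepsilon^{-2}\,\mathbb P_x(\,\cdot\,;\omega_t=x).$$

**Lemma 2.2.** *Suppose that $A$ is random and $\mathbb EF(g)^2\le\|g\|^2$ for all $g$. For $W\subset\Lambda$,*
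$$\nu_x\big(\mathbb E[1-\cos A(\omega)];\ \omega\text{ visits }W\big)\le C\ell^2(1+\operatorname{dist}(x,W))^{-2}.$$

*Proof.* By halving and Doob's inequality, the loops that reach distance $d\ge1$ have mass at most $Cd^{-2}\int_0^\infty e^{-t}(1+\bar p_t)\,dt\le C\ell d^{-2}$. This handles $\operatorname{dist}(x,W)\ge1$.

Loops that stay within distance $1$ are planar, and for them $\mathbb E[1-\cos A(\omega)]\le\min(2,\|n_\omega\|^2)$. By Lemma 2.1, they contribute at most $C+C\ell\int_0^1\bar p_t\,dt\le C\ell^2$. ∎

## 3. The lattice model and its correlation inequalities

### 3.1. Characters and walls

Write $\phi=re^{i\vartheta}$. Let $\mathbb G$ be the group of pairs $(A,\vartheta)$ with $\operatorname{div}A=0$, modulo
$$(A,\vartheta)\sim(A+n,\ \vartheta-n\cdot x+c),\qquad n\in M^{-1}\mathbb Z^2,\ c\in\mathbb R .$$
It is a connected abelian Lie group, and Lebesgue measure on the slice projects to its Haar measure. The law of $r$ and the $\mathbb G$-variable is translation invariant.

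For a path $\omega$ from $x$ to $y$ and a real function $g$, define the characters
$$e_\omega=e^{i(A(\omega)+\vartheta(y)-\vartheta(x))},\qquad e_{[g]}=e^{iF(g)}.$$
We write characters additively, as $e_k$, and put $\hat\mu(k)=\mu(e_k)$. Since $\tilde A$ is a linear function of $F$,
$$e^{i\tilde A(h)}\prod_i\overline{\tilde\phi(x_i)}\tilde\phi(y_i)=e_k\prod_ir(x_i)r(y_i),\qquad k=\sum_i[x_i,y_i]+[\psi].\tag{3.1}$$
Here $\psi=\mathcal L_0^{-1}\operatorname{curl}(j-\chi_\varepsilon\int j)$, where $j$ is $h$ minus the currents of the segments $[x_i,y_i]$.

For $W\subset\Lambda$ and $\beta\in\{0,1\}$, the *wall model* $\mu^m_{W,\beta}$ is obtained from (1.1) in two steps. First set $r=0$ on $W$, keeping the phases there as uniform variables. Then multiply the term $F(x_0)^2$ by $\beta$, where $x_0$ is a fixed plaquette with a corner in $W$.

If $\beta=0$, the plaquette $x_0$ absorbs the constraint $\int F=0$. Suppose also that $\Lambda\setminus W$ is a union of squares separated by sites of $W$. Then the gauge-invariant variables of different squares are independent, and their laws do not depend on $M$.

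Write $\mu\succeq\mu'$ if $m\le m'$, $W\subset W'$ and $\beta\ge\beta'$.

**Lemma 3.1.** *Let $\mu\succeq\mu'$ be wall models.*

1. *The moduli can be coupled with $r\ge r'$. Whenever $r\ge r'$, we have $0\le\mu'(e_k\mid r')\le\mu(e_k\mid r)\le1$.*
2. *If $\beta=1$ or $g(x_0)=0$, then $\mu(e^{iF(g)}\mid r)\ge e^{-\|g\|^2/2}$ and $\mu(e^{F(g)})\le e^{\|g\|^2/2}$.*
3. *$\mu(r(x)\le s)\le Cs^2$ for $x\notin W$.*
4. *Let $m=m'$ and $d(k)=\hat\mu(k)-\hat\mu'(k)$. Then*
$$|\hat\mu(k+a)\hat\mu'(k)-\hat\mu(k)\hat\mu'(k+a)|\le d(a)^{1/2}.\tag{3.2}$$
*If $g(x_0)=0$ and $|s|\le1$, then also*
$$d([sg])^{1/2}\le d([g])^{1/2}+C\|g\|^3.\tag{3.3}$$

*Proof.* Given $r$, the density on $\mathbb G$ is a Gaussian in $F$ times $\exp(\sum_bJ_b\cos b)$. Here $b=xy$ runs over the edges, $J_b=r(x)r(y)$, and $\cos b=\operatorname{Re}e_b$. All expectations of characters are real, by the symmetry $(A,\vartheta)\to-(A,\vartheta)$.

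The homomorphism $(u,v)\mapsto(u-v,u+v)$ of $\mathbb G^2$ is onto and has finite kernel. So independent samples of $\mu(\cdot\mid r)$ and $\mu'(\cdot\mid r')$ can be written as $u-v$ and $u+v$. The logarithm of the density of $(u,v)$ is
$$f(u)+f(v)+(\beta-\beta')\varepsilon^2F_u(x_0)F_v(x_0)+\sum_b\big[(J_b+J_b')\cos b(u)\cos b(v)+(J_b-J_b')\sin b(u)\sin b(v)\big]$$
for some $f$. If $r\ge r'$, expanding the exponential writes this density as $\sum_\alpha c_\alpha f_\alpha(u)f_\alpha(v)$ with $c_\alpha\ge0$. Hence $\mathcal Q(G,H)=\mathbb E[G(u)H(v)]$ is a positive semidefinite symmetric form, and
$$\mu(e_k\mid r)-\mu'(e_k\mid r')=2\mathcal Q(\sin k,\sin k)\ge0 .$$
Comparison with $r'=0$ gives nonnegativity and the first bound in part 2.

Given the other moduli, the density of $r(x)$ has logarithmic derivative
$$r^{-1}-4r-\varepsilon^2(\lambda r^3+m_\varepsilon r)+\sum_{y\sim x}r(y)\,\mu(e_{xy}\mid r).$$
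This is nondecreasing in the other moduli, in $\beta$ and in $-m$. Ordered one-site conditional laws give an ordered coupling, by Holley's theorem [Hol74, Pre74]. Dropping the last sum gives part 3.

Expand $\exp(\sum J_b\cos b)$ in characters and integrate out everything except $F$. The density of $F$ relative to the Gaussian becomes a positive combination of functions $\cos F(g')$. Centered jointly Gaussian variables satisfy $\mathbb E[e^Y\cos Z]\le\mathbb Ee^Y\,\mathbb E\cos Z$. This proves the second bound in part 2.

For part 4, take $r$ and $r'$ independent. The quantities $J_b\pm J_b'$ are polynomials with nonnegative coefficients in the variables $r\pm r'$. The one-site integrals of $(r+r')^i(r-r')^j$ are nonnegative: by symmetry off $W'$, and because $r'=0$ on $W'$. So the form $\mathcal Q$ of the product measure $\mu\otimes\mu'$ is also positive semidefinite, and $d(k)=2\mathcal Q(\sin k,\sin k)$.

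The left side of (3.2) equals $2|\mathcal Q(\sin a,\sin(2k+a))|$. Now use Cauchy–Schwarz and $d\le1$. For (3.3), use the triangle inequality for $\mathcal Q$, the bound $|\sin sz-s\sin z|\le|z|^3$, and part 2. ∎

Thus $S_{M,\varepsilon}$ is nonnegative and nonincreasing in $m$. Telescoping the ratio $\hat\mu/\hat\mu'$ with (3.2) gives the **chain inequality**: if $k=a_1+\dots+a_n$ and $\hat\mu'\ge w>0$ on all partial sums, then
$$d(k)\le w^{-2}\sum_id(a_i)^{1/2}.\tag{3.4}$$

### 3.2. Integration by parts

For a polynomial $\Psi$ in $\phi,\bar\phi$ with bounded coefficients depending on $A$, and $z\notin W$,
$$\mu\big([\mathcal L_A\phi+2U'(r^2)\phi](z)\,\Psi\big)=2\varepsilon^{-2}\mu\big(\partial\Psi/\partial\bar\phi(z)\big).\tag{3.5}$$
For a function $T\ge0$, the factor that changes $U(r^2)$ into $U(r^2+2T)$ is
$$E_T=\exp\Big(-\int(\lambda r^2+m_\varepsilon)T-\lambda\int T^2\Big).$$

**Lemma 3.2** ([BFSp82]). *Let the walk be killed on $W$, and let $\omega^s$ be its restriction to $[0,s]$. Then*
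$$\mu(\phi(x)\Psi E_T)=\mathbb E_x\,\mu\big(e^{iA(\omega^t)}\phi(\omega_t)\Psi E_{T+T_{\omega^t}}\big)+\frac2{\varepsilon^2}\int_0^t\mathbb E_x\,\mu\Big(e^{iA(\omega^s)}\frac{\partial\Psi}{\partial\bar\phi(\omega_s)}E_{T+T_{\omega^s}}\Big)\,ds .$$

*Proof.* Differentiate the first term on the right in $t$. This replaces $\phi(\omega_t)$ by $-[\mathcal L_A\phi+2U'(r^2+2T+2T_{\omega^t})\phi](\omega_t)$. Apply (3.5) with the shifted potential. ∎

**Lemma 3.3.** *Let $q\ge1$ be an integer. In every wall model, $\|r(x)\|_{L^{2q}(\mu)}\le C\sqrt{q\ell}$. Under (1.1), every probability density $f$ on $B_R$ satisfies*
$$\|\tilde\phi(f)\|_{L^{2q}(\mu)}\le C\sqrt\ell+C\sqrt{q\min(\ell,\|f\|^2)}.$$

*Proof.* By Lemma 3.1 it suffices to treat (1.1). Let $\Phi=\sum_xc_x\tilde\phi(x)$, where $c$ is a probability vector, and let $G_A=(\mathcal L_A+\ell)^{-1}$. In one factor $\Phi$ of $|\Phi|^{2q}$, write $\phi=G_A(\mathcal L_A+\ell)\phi$ and use (3.5).

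Since $|G_A|\le G_0$, the derivative term is at most $2q\mathcal G\,\mu(|\Phi|^{2q-2})$. Here
$$\mathcal G=\sum c_xc_yG_0(x,y)\le C\ell,$$
and also $\mathcal G\le C\|f\|^2$ when $\Phi=\tilde\phi(f)$.

The other term contains the factor $\ell-m_\varepsilon-\lambda r(z)^2$. By the Feynman–Kac formula, it multiplies a positive combination of characters times monomials in $r$. By Lemma 3.1(1), we may replace the factor by its positive part. Now $(\ell-m_\varepsilon-\lambda r^2)_+\,r\le C\ell^{3/2}$ and $\int G_0=1/\ell$. So this term is at most $C\sqrt\ell\,\mu(|\Phi|^{2q-1})$.

Hölder's inequality gives $\|\Phi\|_{2q}^2\le2q\mathcal G+C\sqrt\ell\,\|\Phi\|_{2q}$. ∎

In particular, $X$ and the monomials (3.1) have $L^2(\mu)$ norm at most $(Cq\ell)^q$, which is read as $1$ for $q=0$. For $q\le\sqrt\ell$ this is $\varepsilon^{-o(1)}$. It therefore suffices to prove Theorem 1.4 for small $\varepsilon$.

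## 4. Ultraviolet estimates

We prove (1.3). By summing over the spacings $3^{-j}\varepsilon$, we may assume $\varepsilon/3\le\varepsilon'\le\varepsilon$. In this section primes refer to the finer lattice.

Write $\Pi$ for any quantity $C(M\ell)^{C'}$ with $C'$ absolute. Since $M\le\varepsilon^{-\delta}$, taking $\delta$ small makes $\Pi$ smaller than any prescribed power of $1/\varepsilon$.

### 4.1. A common Gaussian space

Regard lattice functions as step functions on $\mathbb T=\mathbb R^2/2\pi M\mathbb Z^2$, and extend operators by zero. Under $\mathbb P$, let $\xi$ be a real white noise on $\mathbb T$, let $\zeta$ be a complex white noise, and let $h_0$ be uniform on $[0,M^{-1})^2$. All three are independent.

Let $F$ have Fourier coefficients $\hat\xi(p)$ for $0\ne p\in(-\pi/\varepsilon,\pi/\varepsilon)^2$, and put $A=h_0+\operatorname{curl}^*\mathcal L_0^{-1}F$. This is another fundamental domain for $\mathbb G$, and $X$ does not depend on that choice. Set
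$$K=\ell^5,\qquad N=\varepsilon^{-1/20},\qquad\tau=\varepsilon^{1/400},\qquad a=\frac\ell{2\pi},\qquad H=\mathcal L_A-a+K\ge1 .$$
The same $K,N,\tau$ are used on both lattices.

Given $A$, let $\phi=\phi_{\rm lo}+\phi_{\rm hi}$, where $\phi_{\rm lo}=\sqrt2H^{-1/2}e^{-\tau H/2}\zeta$. The field $\phi_{\rm hi}$ is an independent complex Gaussian with covariance $C_{\rm hi}=2\int_0^\tau e^{-tH}dt$.

The model is then represented by $\mu\propto e^{-\mathcal D-V}\mathbb P$, where
$$\mathcal D=\log\frac{\det H}{\det H_0}=\int_0^\infty\operatorname{Tr}(e^{-tH_0}-e^{-tH})\frac{dt}t,\qquad V=\int\frac\lambda4|\phi|^4+\frac12\Big(m-K-\frac{2\lambda\ell}\pi\Big)|\phi|^2,$$
and $H_0$ is $H$ at $A=0$. We have $\mathcal D\ge0$ and $V\ge-\Pi$. Also $\mathbb E(\mathcal D+V)\le\Pi$, by Lemma 2.2. Jensen's inequality therefore gives
$$d\mu/d\mathbb P\le e^\Pi,\qquad d\mu'/d\mathbb P\le e^\Pi.\tag{4.1}$$

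Let $E=\{\|A\|_\infty,\|A'\|_\infty\le\ell^2\}$. The proof of Lemma 3.1(2) applies to every linear functional of $\xi$, and $A(x)-h_0$ has Gaussian variance at most $C\ell$. So $E^c$ has probability at most $\varepsilon^{-C}e^{-c\ell^3}$ under both $\mu$ and $\mu'$.

Write $Y\approx Z$ if, for some absolute $\alpha>0$ and all small $\delta$ and $\varepsilon$,
$$\mathbb P\big(E\cap\{|Y-Z|>\varepsilon^\alpha\}\big)\le\exp(-\varepsilon^{-\alpha}).$$
A Gaussian polynomial $Z$ of degree at most four satisfies $\mathbb P(|Z|>s\|Z\|_{L^2})\le Ce^{-c\sqrt s}$, by hypercontractivity. Thus $Z\approx0$ if its $L^2$ norm is at most $\Pi$ times a fixed positive power of $\varepsilon$. We also use this conditionally on $h_0$ or on $(A,A')$.

### 4.2. Comparison of the actions

**Lemma 4.1.** *On $E$, outside an event of probability $\exp(-\varepsilon^{-\alpha})$, we have $\|H^{-1}-H'^{-1}\|_{\rm HS}\le\varepsilon^{1/90}$.*

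*Proof.* *Step 1: reduction to a matrix.* Put $\mathcal V=\mathcal L_A-\mathcal L_0-a$ and $G=(\mathcal L_0+K)^{-1}$. Expand $e^{i\varepsilon A}$. The term linear in $A$ without a derivative is $-i\operatorname{div}A=0$. So on $E$,
$$\|\mathcal Vv\|\le C\ell^2\|Dv\|+C\ell^4\|v\| .$$
Let $P$ project onto the modes $|p|\le N$. Then $\|\mathcal VG\|\le\frac12$, $\|G(1-P)\|\le CN^{-2}$ and $\|\mathcal VG(1-P)\|\le C\ell^2/N$. Replacing each $G$ by $GP$ in $H^{-1}=\sum_nG(-\mathcal VG)^n$ gives
$$\|H^{-1}-(PHP)^{-1}\|\le C\ell^2/N,$$
where the second inverse is taken on the range of $P$. In the Fourier basis, $PHP$ has entries
$$(|p|^2+K)\delta_{pp'}+\frac1{|\Lambda|}\int_\Lambda e^{i(p'-p)\cdot x}\big((p+p')\cdot A+|A|^2-a\big)+O(\varepsilon N^3\ell^6).$$

*Step 2: comparison of the entries.* The symbols of $\operatorname{curl}^*\mathcal L_0^{-1}$ on the two lattices are $O(|p|^{-1})$ and differ by $O(\varepsilon)$. This controls the terms linear in $A$.

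The centered part of a Fourier coefficient of $|A-h_0|^2$, at frequency at most $2N$, lies in the second chaos. Modes above $\varepsilon^{-1/2}$ contribute variance at most $\Pi\varepsilon$. The remaining parts on the two lattices differ in $L^2$ by at most $\Pi\varepsilon$.

For the mean, use
$$\mathbb E|A-h_0|^2=\int_0^\infty\big(p_t^\Lambda(0)-|\Lambda|^{-1}\big)\,dt .$$
By (2.1), the part $t\le\varepsilon$ minus $a$ is the same on both lattices up to $O(\varepsilon)$. The parts $t\ge\varepsilon$ differ by $O(\varepsilon)$, because the symbol of $\mathcal L_0$ is $|p|^2+O(\varepsilon^2|p|^4)$.

Hence, outside an event as in the statement, all entries differ by at most $\varepsilon^{1/3}$.

*Step 3: conclusion.* The matrices are at least $1$ and have size at most $C(MN)^2\le\varepsilon^{-1/9}$. Passing to step functions changes a function in the range of $P$ by a relative error $C\varepsilon N$. Thus $\|H^{-1}-H'^{-1}\|\le\varepsilon^{1/21}$.

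The Feynman–Kac formula gives $\operatorname{Tr}H^{-3/2}\le\operatorname{Tr}(\mathcal L_0+1)^{-3/2}\le CM^2$. Conclude with $\|B\|_{\rm HS}^2\le\|B\|^{1/2}\operatorname{Tr}|B|^{3/2}$. ∎

For self-adjoint $B,B'$ we have $\|f(B)-f(B')\|_{\rm HS}\le\operatorname{Lip}(f)\|B-B'\|_{\rm HS}$. We apply this to
$$f_1(y)=\sqrt{2y}\,e^{-\tau/2y},\qquad f_2(y)=\Big(\int_\tau^\infty e^{-t/y}\frac{dt}t\Big)^{1/2}.$$
Both vanish at $0$ and have Lipschitz constant at most $C/\tau$. So Lemma 4.1 gives
$$\|f_1(H^{-1})-f_1(H'^{-1})\|_{\rm HS}\approx0,\qquad\operatorname{Tr}f_2(H^{-1})^2\approx\operatorname{Tr}f_2(H'^{-1})^2.\tag{4.2}$$

**Lemma 4.2.** *There is a deterministic constant $c_*$ such that $\mathcal D+V\approx\mathcal D'+V'+c_*$.*

*Proof.* *(1) The determinant.* The part $t\ge\tau$ of $\mathcal D$ is a constant minus $\operatorname{Tr}f_2(H^{-1})^2$, which is handled by (4.2). The remaining part is
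$$\int_\Lambda dx\int_0^\tau\frac{dt}t\,e^{-(K-a)t}\varepsilon^{-2}\,\mathbb E_x[1-\cos A(\omega);\omega_t=x].$$
Noncontractible loops contribute at most $\Pi\tau$, by halving and the fourth moment of the displacement. For planar loops, replace $1-\cos A(\omega)$ by $\frac12F(n_\omega)^2$. On $E$ this costs at most $\Pi\tau$, by Lemma 2.1(1).

What is left is $|\Lambda|^{-1}\sum_p\Gamma(p)|\hat\xi(p)|^2$, where $0\le\Gamma(p)\le C\min(\tau,\ell|p|^{-2})$ by Lemma 2.1(2). Its variance is at most $C\sum_p\Gamma(p)^2\le\Pi\tau$. So the part $t\le\tau$ is $\approx$ a constant.

*(2) The potential.* We have $|C_{\rm hi}|\le C\ell$ and $\int|C_{\rm hi}(x,y)|\,dy\le2\tau$. Expand $V$ in Wick powers of $\phi_{\rm hi}$. This shows that $V-\mathbb E[V\mid A,\phi_{\rm lo}]$ has conditional variance at most $\Pi\tau$.

With $s(x)=C_{\rm hi}(x,x)$,
$$\mathbb E\big[|\phi|^4\mid A,\phi_{\rm lo}\big]=|\phi_{\rm lo}|^4+4s|\phi_{\rm lo}|^2+2s^2 .$$
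On $E$, Lemma 2.1(1) and (2.1) give
$$s(x)=\frac\ell\pi+\frac1{2\pi}\log\tau+c_1+O(\Pi\tau),$$
with $c_1$ absolute. The term $\ell/\pi$ cancels the counterterm in $V$. Hence, up to a constant,
$$V\approx\int\frac\lambda4|\phi_{\rm lo}|^4+\Big(\frac{m-K}2+\frac\lambda{2\pi}\log\tau+\lambda c_1\Big)|\phi_{\rm lo}|^2 .$$
The same functional appears on the finer lattice. Its values at $\phi_{\rm lo}=f_1(H^{-1})\zeta$ and at $\phi'_{\rm lo}$ differ by a quartic polynomial in $\zeta$. The $L^2$ norm of that polynomial is at most $\Pi\|f_1(H^{-1})-f_1(H'^{-1})\|_{\rm HS}$. Apply (4.2). ∎

### 4.3. Proof of (1.3)

The comparison of symbols above gives $\bar A\approx\bar A'$ and $\tilde A(h)\approx\tilde A'(h)$. The contribution of $\phi_{\rm hi}$ to $\tilde\phi(f_i)$ has conditional variance at most $C\tau\|f_i\|^2$. Together with (4.2) and $\|f_i\|\le\varepsilon^{-\delta}$, this gives $\tilde\phi(f_i)\approx\tilde\phi'(f_i)$, and likewise for $f_i'$.

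Fix $\delta$ so small that $\Pi\le\frac12\varepsilon^{-\alpha}$ in (4.1). Then all these approximations and Lemma 4.2 hold outside an event of probability at most $\varepsilon$ under both $\mu$ and $\mu'$. Off that event, $d\mu/d\mu'=1+O(\varepsilon^\alpha)$. By Lemma 3.3 and Cauchy–Schwarz,
$$|\mu(X)-\mu'(X')|\le C(q+1)(Cq\ell)^q\big(\varepsilon^\alpha+\varepsilon^{1/2}\big).$$
This proves (1.3). ∎

## 5. Infrared estimates

We prove (1.4). Let $M\ge\varepsilon^{-\delta/2}$ and $\mu=\mu^m_{M,\varepsilon}$. Define the scales
$$L=\varepsilon^{-\delta/4},\qquad\eta=L^{-1/2},\qquad\tau=\eta^{1/10},\qquad\sigma=\tau^{1/70},$$
with $L$ and $\sigma$ rounded to multiples of $\varepsilon$. Let $Q=[-L,L]^2$. The *box model* $\mu_Q$ is the wall model with $W=Q^c$ and $\beta=0$.

### 5.1. Estimate of the mean of $|\phi|^2$

**Lemma 5.1.** *Let $Z^m$ and $Z^m_{W,\beta}$ be the partition functions. For some $c_W$ independent of $m$,*
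$$\big|\log Z^m-\log Z^m_{W,0}-c_W\big|\le C\ell^2\int_\Lambda(1+\operatorname{dist}(x,W))^{-2}dx+\log\#\Lambda .$$

*Proof.* The ratio $Z_{W,1}/Z_{W,0}$ is the expectation of $\exp(-\frac12\varepsilon^2F(x_0)^2)$ under $\mu_{W,0}$. This function is positive definite. By Lemma 3.1(1), the ratio lies between its value at $r=0$, which is $(\#\Lambda)^{-1/2}$, and $1$. So it suffices to treat $\beta=1$.

Given $A$, split the Gaussian field of covariance $2(\mathcal L_A+1)^{-1}$ into independent parts $\phi^W+\varphi$. Here $\phi^W$ vanishes on $W$. With $t_W$ the hitting time of $W$,
$$\varphi(x)=\mathbb E_x\big[e^{-t_W}e^{iA(\omega)}\varphi(\omega_{t_W})\big].$$
Put $V(\phi)=\int(U(|\phi|^2)-\frac12|\phi|^2)$ and
$$Y=\int_\Lambda\nu_x\big(1-\cos A(\omega);\ \omega\text{ visits }W\big)\,dx+V(\phi^W+\varphi)-V(\phi^W).$$
Up to a constant, the first term is the logarithm of the ratio of the two determinants.

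Extend $\mu_{W,1}$ by the Gaussian field $\varphi$, and call the result $\mu^*$. Then $\mu\propto e^{-Y}\mu^*$ and $Z/Z_{W,1}=e^{c_W}\mu^*(e^{-Y})$. Jensen's inequality gives
$$-\mu^*(Y)\le\log(Z/Z_{W,1})-c_W\le-\mu(Y).$$

Under both measures, the first term of $Y$ is bounded by Lemmas 2.2 and 3.1(2). Under both, $\|\varphi(y)\|_{L^4}\le C\sqrt\ell$ for $y\in W$. Hence
$$\|\varphi(x)\|_{L^4}\le C\sqrt\ell\,\mathbb E_xe^{-t_W}\le C\sqrt\ell\,(1+\operatorname{dist}(x,W))^{-2}.$$
Lemma 3.3 then gives $\|\phi^W(x)\|_{L^4}\le C\sqrt\ell$ under both measures. Hölder's inequality bounds the rest of $Y$. ∎

**Corollary 5.2.** *For all $m\in I$ outside a set of measure $C\ell^2\eta$,*
$$\mu(r(x)^2)-\mu_{3Q}(r(x)^2)\le\eta\qquad\text{for all }x\in Q.\tag{5.1}$$

*Proof.* Fill the torus with translates of $Q$ separated by single lattice lines, and let $W$ be the rest. The leftover strip has area at most $CML$. Since $L^2\le CM$, the bound in Lemma 5.1 is at most $C\ell^2|\Lambda|/L$.

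We have $\partial_m\log Z=-\frac12\int\mu(r^2)$, and likewise for $Z_{W,0}$. Apply Lemma 5.1 at the two ends of $I$. The differences $\mu(r(x)^2)-\mu_{W,0}(r(x)^2)$ are nonnegative, so
$$\int_I\min_{y\in Q}\big(\mu(r^2)-\mu_Q(r(y)^2)\big)\,dm\le C\ell^2/L .$$
For $x,y\in Q$ we have $x-y+Q\subset3Q$. Hence $\mu_{3Q}(r(x)^2)\ge\mu_Q(r(y)^2)$. Apply Markov's inequality. ∎

### 5.2. A lower bound for characters

**Lemma 5.3.** *Let $\mu'$ be a wall model. Let $k=\sum_{i\le q}[x_i,y_i]+[g]$, where $q\le\ell$ and $g(x_0)=0$. Suppose that the segments have length at most $C$ and lie at distance at least $L/2$ from $W$. Then*
$$\hat\mu'(k)\ge\exp\big(-C(q\sqrt\ell+q^2+\|g\|^2)\big).$$

*Proof.* For $q=0$ this is Lemma 3.1(2). Otherwise put $P=\prod_ir(x_i)r(y_i)$. By Lemmas 3.1(1) and 3.3,
$$\mu'(Pe_k)\le(Cq\ell)^q\,\hat\mu'(k)^{1/2}.$$
So it suffices to bound $\mu'(Pe_k)$ from below.

Apply Lemma 3.2 successively to $\phi(y_1),\dots,\phi(y_q)$. All the resulting terms are nonnegative. Keep only those in which the $i$th walk $\omega^i$ ends at $x_i$. Let $n$ be the total winding number of the loops $[x_i,y_i]+\omega^i$, and let $T=\sum T_{\omega^i}$. When the paths stay within distance $L/4$ of their starting points, the integrand is
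$$\mu'\big(e^{iF(g+n)}E_T\big)\ge\exp\Big(-\tfrac12\|g+n\|^2-C\ell\int T-\lambda\|T\|^2\Big).\tag{5.2}$$
Here we used Lemma 3.1(2), Jensen's inequality and Lemma 3.3.

Let $t=1/\ell$. On each segment choose $J\asymp\sqrt\ell$ points, at most $\sqrt t/3$ apart. Require $\omega^i$ to be within $\sqrt t/3$ of the $j$th point at time $jt$, and let its last leg have duration in $[t,2t]$. By the lower bound on $p_t$, these paths have total weight at least $c^{qJ}$.

Given the positions at these times and the durations, the paths consist of at most $qJ$ independent bridges. The winding number $n$ is the sum of the $n_\omega$ of these bridges and the winding numbers of $q$ closed polygons of bounded length. By the isoperimetric inequality, the polygons contribute at most $Cq$ to $\|n\|$. Separating mean and variance in Lemma 2.1(3),
$$\mathbb E\big(\|n\|^2+\|T\|^2\big)\le C\big(q^2+qJt\ell+(qJ)^2t\big)\le C(q\sqrt\ell+q^2).$$
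Also $\ell\int T\le Cq\sqrt\ell$. By Markov's inequality and Lemma 2.1(1), with conditional probability at least $\frac12$ the paths stay in the required region and (5.2) has the required size. ∎

### 5.3. From $|\phi|^2$ to all characters

**Proposition 5.4.** *Let $\mu'=\mu^m_{W,0}$. Let $\mathcal B\supset B_{R+2}$ be a union of one or two balls of radius $2\sigma^{-1/4}$, at distance at least $L$ from $W$. Suppose that*
$$\mu(r(x)^2)-\mu'(r(x)^2)\le\eta\qquad\text{whenever }\operatorname{dist}(x,\mathcal B)\le L/2 .$$
*Let $k=\sum_{i\le q}[x_i,y_i]+[\psi]$, with $q\le c\sqrt\ell$ and $x_i,y_i\in B_{R+2}$. Suppose that $\psi$ is supported in $\mathcal B$, is constant on the squares of a grid of side $\sigma$, and satisfies $\|\psi\|\le C(q+1)$. Then $d(k)\le C\sigma^{1/4}$.*

*Proof.* Couple $r\ge r'$, and put $\delta_k=\mu(e_k\mid r)-\mu'(e_k\mid r')\in[0,1]$. Then $d(k)=\mathbb E\delta_k$. All starting points below are within a bounded distance of $\mathcal B$.

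*Step 1: short paths.* Apply Lemma 3.2 with $\Psi=\bar\phi(x)$ and time $\tau$:
$$\mu(r(x)^2)=\mathbb E_x\,\mu\big(r(x)r(\omega_\tau)E_{T_\omega}e_\omega\big)+\frac2{\varepsilon^2}\int_0^\tau\mathbb E_x\big[\mu(E_{T_{\omega^s}}e_{\omega^s});\omega_s=x\big]\,ds .$$
Subtract the same identity for $\mu'$. Note that $E_{T_\omega}\le2$, since $\ell\tau\to0$. The walk leaves $B(x,\ell^2\sqrt\tau)$ with probability at most $Ce^{-c\ell^2}$, so such paths contribute less than any power of $\varepsilon$.

For any other path, of duration $s$,
$$0\le E_{T_\omega}(r')-E_{T_\omega}(r)\le\min\Big(2,\ 2\lambda\int T_\omega(r^2-r'^2)\Big).$$
This difference has mean at most $Cs\eta$ and $L^2$ norm at most $C\sqrt{s\eta}$. So the closed paths contribute at least $-C\eta\int_0^\tau s\bar p_s\,ds\ge-C\eta$. An open path ending at $y$ contributes at least
$$\mathbb E\big[r'(x)r'(y)E_{T_\omega}(r')\,\delta_\omega\big]-C\ell\sqrt{\tau\eta}.$$
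The total is at most $\eta$. Therefore
$$\mathbb E_x\Big[\mathbb E\big[r'(x)r'(\omega_\tau)E_{T_\omega}(r')\,\delta_\omega\big];\ \omega\subset B(x,\ell^2\sqrt\tau)\Big]\le C\sqrt\eta.\tag{5.3}$$

Call a path *tame* if it stays in this ball, $\|T_\omega\|\le1$ and $\|n_\omega\|^2\le\tau\ell^2$. For a tame path, $E_{T_\omega}(r')\ge c$ unless $\int T_\omega r'^2>1$. By Lemma 3.3, that event has probability at most $(Cp\ell\tau)^p$ for every integer $p\ge1$. By Lemma 3.1(3), $r'(x)r'(y)\ge\eta^{1/4}$ outside an event of probability $C\eta^{1/4}$. So (5.3) gives
$$\mathbb E_x[d(\omega);\ \omega\text{ tame}]\le C\eta^{1/4}.$$

Call a tame path *good* if $d(\omega)\le\eta^{1/5}$. By Lemma 2.1 and Markov's inequality, the probability that $|\omega_\tau-x|\le\sqrt\tau$ and $\omega$ is not good is $o(1)$. Since $p_\tau\ge c/\tau$ on this disc, good paths from $x$ reach all of $B(x,\sqrt\tau)$ except a set of area $o(\tau)$.

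Hence, whenever $|x-x'|\le\sqrt\tau$, there are good paths from $x$ and from $x'$ with a common endpoint.

*Step 2: segments.* Cut a segment $[x,y]$ of bounded length into $O(\tau^{-1/2})$ pieces of length at most $\sqrt\tau$, all but the last of length at least $\sqrt\tau/2$. Replace each piece by a good path followed by the reversal of another, as in Step 1.

The resulting character is $[x,y]+[g]$. Here $g$ is a sum of $O(\tau^{-1/2})$ winding numbers. Each has squared norm at most $C\tau\ell^2$, and their supports overlap at most $C\ell^2$ times. So $\|g\|^2\le C\ell^4\sqrt\tau$.

Each partial sum consists of at most two segments and a term $[g']$ with $\|g'\|\le1$. By Lemma 5.3, (3.4) applies with $w=e^{-C\sqrt\ell}$. Removing $[g]$ changes $d$ by at most $2\|g\|$, by Lemma 3.1(2). Thus
$$d([x,y])\le Ce^{C\sqrt\ell}\tau^{-1/2}\eta^{1/10}+C\ell^2\tau^{1/4}\le\tau^{1/5}.$$

*Step 3: squares.* For a square $S$ of side $\sigma$, the character $[1_S]$ is a sum of four segments. By (3.4),
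$$d([1_S])\le Ce^{C\sqrt\ell}\tau^{1/10}\le\sigma^6 .$$
Since $\|1_S\|=\sigma$, inequality (3.3) gives $d([s1_S])^{1/2}\le C\sigma^3$ for all real $|s|\le1$.

*Step 4: conclusion.* Write $\psi$ as a sum of terms $s1_S$ with $|s|\le1$, using terms of one sign on each square. The number of terms is at most
$$\sigma^{-2}\big(\|\psi\|_1+|\operatorname{supp}\psi|\big)\le C(q+1)\sigma^{-5/2}.$$
Apply (3.4) to these terms and the $q$ segments. By Lemma 5.3, we may take
$$w^{-2}=\exp\big(C(q\sqrt\ell+q^2+1)\big),$$
which is at most $C\sigma^{-1/8}$ if $c$ is small. Hence $d(k)\le C(q+1)\sigma^{3/8}\le C\sigma^{1/4}$. ∎

### 5.4. Proof of (1.4)

**Lemma 5.5.** *Let $\psi$ be as in (3.1), with $x_i,y_i\in B_{R+2}$. There is a function $\psi^\sigma$ as in Proposition 5.4, supported in $B_{2\sigma^{-1/4}}$ and independent of $M$, such that $\|\psi-\psi^\sigma\|\le C(q+1)\sigma^{1/8}$.*

*Proof.* By linearity, assume that $j$ is $h$ or one segment. The current $j-\chi_\varepsilon\int j$ has zero integral, bounded support and bounded $L^1$ norm. Its Fourier transform is at most $C(\langle p_1\rangle^{-1}+\langle p_2\rangle^{-1})$. So
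$$|\hat\psi(p)|\le C\langle p\rangle^{-1}\big(\langle p_1\rangle^{-1}+\langle p_2\rangle^{-1}\big).$$
Remove the frequencies $|p|\lesssim\sigma^{1/8}$ with a smooth cutoff. This costs $C\sigma^{1/8}$ in $L^2(\Lambda)$.

What remains is the periodization of a function $\psi^\flat$ on $\varepsilon\mathbb Z^2$, which is independent of $M$ and bounded in $H^{1/4}$. Five integrations by parts in the multiplier give $|\psi^\flat(z)|\le C\sigma^{-1/2}|z|^{-5}$ for $|z|\ge\sigma^{-1/4}$.

Let $\psi^\sigma$ be the average of $\psi^\flat$ on each grid square meeting $B_{\sigma^{-1/4}}$, and zero elsewhere. Averaging costs $C\sigma^{1/4}$. The periodized tail has norm at most $C\sigma^{1/2}$. ∎

Let $m$ satisfy (5.1), and take $\mu'=\mu_{3Q}$. Consider a monomial $P(r)e_k$ as in (3.1). Let $k^\sigma$ be $k$ with $\psi^\sigma$ in place of $\psi$. By Lemma 3.1(2),
$$|\mu(Pe_k)-\mu(Pe_{k^\sigma})|\le\|P\|_{L^2}\|\psi-\psi^\sigma\| .$$
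In the monotone coupling,
$$0\le\mu(Pe_{k^\sigma})-\mu'(Pe_{k^\sigma})\le\|P\|_{L^2}\,d(k^\sigma)^{1/2}+\mathbb E[P(r)-P(r')].$$
Since $\mathbb E(r(x)-r'(x))^2\le\eta$, the last term is at most $2q(Cq\ell)^q\sqrt\eta$. Proposition 5.4 and Lemma 5.5 now give
$$|\mu(Pe_k)-\mu'(Pe_{k^\sigma})|\le C(q+1)(Cq\ell)^q\sigma^{1/8}.$$

The number $\mu'(Pe_{k^\sigma})$ does not depend on $M$. Integrate against the densities $f_i,f_i'$, and compare the results for $M$ and $M'$. The excluded masses contribute at most $C(Cq\ell)^q\ell^2\eta$. This proves (1.4) and completes the proof of Theorem 1.4. ∎

## 6. Convergence of the lattice Abelian–Higgs measures

### 6.1. Convergence of correlations

Fix $X$ as in (1.2). Let $\varepsilon_0$ be so small that Theorem 1.4 applies for all $\varepsilon\le\varepsilon_0$. Norms in this subsection are in $L^1(I)$.

By (1.3), the limit $S_M=\lim_{\varepsilon\to0}S_{M,\varepsilon}$ exists. It is continuous in $M$, being a locally uniform limit of the continuous maps $M\mapsto S_{M,2\pi M/n}$, $n$ odd. Theorem 1.4 gives two estimates.

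* For $\varepsilon\le\varepsilon_0$, we have $\|S_{M,\varepsilon}-S_{M_*}\|\le C\varepsilon^\theta$. Here $M_*$ is the largest admissible value not exceeding $\min(M,\varepsilon^{-\delta})$.
* For $M\ge\varepsilon_0^{-\delta}$ and $b\in\{3,5\}$, we have $\|S_{bM}-S_M\|\le CM^{-\theta}$. To see this, pass through an admissible spacing $\varepsilon\asymp M^{-3/(2\delta)}$, at which both (1.3) and (1.4) apply.

Hence $\lim_jS_{3^jM}$ exists and is continuous in $M$. It is unchanged when $M$ is multiplied by $3$ or by $5$. Since $\log5/\log3$ is irrational, it is a function $S_\infty\in L^1(I)$ independent of $M$. Thus
$$\int_I|S_{M,\varepsilon}-S_\infty|\,dm\le C_X(\varepsilon+M^{-1})^{\delta\theta}.\tag{6.1}$$

Now take $X=|\tilde\phi(f)|^{2q}$ and put $\ell_0=q^2+\log(2+\|f\|)$. We may choose $\log(1/\varepsilon_0)\asymp\ell_0$. If $\varepsilon\le\varepsilon_0$, the two estimates above place $S_{M,\varepsilon}$ within distance $C$ of some $S_{M_1}$ with $M_1\le3\varepsilon_0^{-\delta}$. By (1.3), that function is within distance $C$ of $S_{M_1,\varepsilon_1}$ for some $\varepsilon_1\asymp\varepsilon_0^2$.

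Apply Lemma 3.3 at spacing $\varepsilon_1$, or directly if $\varepsilon>\varepsilon_0$. Then enlarge $I$ and use $S_{M,\varepsilon}(m)\le\int_{m-1}^mS_{M,\varepsilon}$. We obtain, uniformly in $M$, $\varepsilon$ and $m\in I$,
$$\|\tilde\phi(f)\|_{L^{2q}(\mu)}\le C\sqrt{\ell_0}+C\sqrt{q\min(\ell_0,\|f\|^2)}.\tag{6.2}$$
For fixed $f$ this is at most $C_fq$. So $|\tilde\phi(f)|$ has a uniformly bounded exponential moment.

### 6.2. Proof of Theorem 1.1

*Step 1: tightness.* Let $\Delta_j$ be the lattice Littlewood–Paley blocks. For $z\in\varepsilon\mathbb Z^2$ put $\bar A_z=\int\chi_\varepsilon(y)A(z+y)\,dy$.

The variables $\Delta_j\tilde A(z)$ and $\bar A_z-\bar A$ are linear in $F$. Their Gaussian variances are at most
$$\frac C{|\Lambda|}\sum_{p\ne0}|p|^{-2}\big|a(p)e^{ip\cdot z}-a(0)\hat\chi_\varepsilon(p)\big|^2\le C\log(2+|z|),$$
where $a$ is the corresponding multiplier. By Lemma 3.1(2), the $L^q$ norms of $\Delta_jA(z)$ and $\bar A_z$ are at most $C_q\log^{1/2}(2+|z|)$.

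Write $\phi(z+y)=e^{-i\bar A_z\cdot y}\tilde\phi_z(y)$. By translation invariance, $\tilde\phi_z$ has the law of $\tilde\phi$. For a lattice function $f$ supported in $B_2$, set $G(p)=\tilde\phi_z(fe^{-ip\cdot y})$.

The correlation functions of $\tilde\phi$ are nonnegative. So $G(p)$ and $\nabla G(p)$ have $L^{2q}$ norms at most $C\|\tilde\phi(|f|)\|_{L^{2q}}$, uniformly in $p$. For $q\ge2$, Sobolev's inequality on unit squares gives
$$|G(\bar A_z)|^{2q}\le C_q\langle\bar A_z\rangle^3\int_{\mathbb R^2}\langle p\rangle^{-3}\big(|G|^{2q}+|\nabla G|^{2q}\big)\,dp .$$
By Hölder's inequality and (6.2), for all $q$ and all $\kappa\in(0,1)$,
$$\|\phi(f(\cdot-z))\|_{L^q}\le C_{q,\kappa}\|f\|_1^{1-\kappa}\|f\|^\kappa\langle z\rangle^\kappa .$$
Cut the kernel of $\Delta_j$ into pieces on unit squares, indexed by $n\in\mathbb Z^2$. The $n$th piece has $L^1$ norm at most $C\langle n\rangle^{-4}$ and $L^2$ norm at most $C2^j\langle n\rangle^{-4}$. Summing,
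$$\|\Delta_j\phi(z)\|_{L^q}\le C_{q,\kappa}2^{j\kappa}\langle z\rangle^\kappa .$$

By Besov embedding, all moments of the lattice $\mathcal C^{-\kappa}(\rho^\kappa)$ norms of $A$ and $\phi$ are uniformly bounded, for every $\kappa>0$. The operator $\mathcal E^\varepsilon$ is uniformly bounded on weighted Besov spaces, and $\mathcal X_{\kappa/2}$ embeds compactly in $\mathcal X_\kappa$ [MP19, Lemmas 2.23–2.24]. This proves assertion 1.

*Step 2: identification of the limit.* Choose a countable set of smooth probability densities whose span is dense in $C_c^\infty$, and a countable dense set of fields $h$. These define countably many observables $X$.

For each of them, $S_\infty$ has a nonincreasing version on $\mathbb R$. Let $\mathcal M_\lambda$ be the set of all jump points of these versions. It is at most countable. If $m\notin\mathcal M_\lambda$, then (6.1) and monotonicity give
$$S_{M_n,\varepsilon_n}(m_n)\to S_\infty(m)$$
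along every sequence in assertion 2.

Since $|\bar A|\le2/M$, Step 1 shows that, for smooth test functions,
$$\tilde\phi(f)-(\mathcal E^\varepsilon\phi)(f)\to0,\qquad\tilde A(h)-(\mathcal E^\varepsilon A)(h)\to0$$
in every $L^q$. So every limit point gives the value $S_\infty(m)$ to $e^{iA(h)}\prod\overline{\phi(f_i)}\phi(f_i')$. Monomials with unequal numbers of $\phi$ and $\bar\phi$ have expectation zero, by phase invariance.

By (6.2), these values determine the characteristic functional of the limit point. The limit point is therefore unique, which proves assertion 2.

*Step 3: exceptional masses.* Let $m\in\mathcal M_\lambda$. The same tightness and moment argument shows that $\mu^{m'}$ converges as $m'\to m\pm$ outside $\mathcal M_\lambda$. The two limits give the values $S_\infty(m\pm)$, which differ for some $X$. A diagonal choice of sequences proves assertion 3. The argument also shows that $m\mapsto\mu^m$ is continuous off $\mathcal M_\lambda$.

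Thus $\mathcal M_\lambda$ is exactly the set where assertion 2 fails. Replacing $\chi$ by $\chi'$ transforms the fields by
$$(\tilde A,\tilde\phi)\mapsto(\tilde A-v,\ e^{iv\cdot x}\tilde\phi),\qquad v=\int\chi'_\varepsilon\tilde A .$$
This preserves convergence in law, so $\mathcal M_\lambda$ does not depend on $\chi$. ∎

*Proof of Corollary 1.2.* In [He26], $m_\varepsilon=-a_{M,\varepsilon}-2b_{M,\varepsilon}$. With $\mathcal L_0(p)$ the symbol of $\mathcal L_0$, these constants are
$$a_{M,\varepsilon}=\frac1{|\Lambda|}\sum_{p\ne0}\frac{|1-\hat\chi_\varepsilon(p)|^2}{\mathcal L_0(p)},\qquad b_{M,\varepsilon}=\frac2{|\Lambda|}\sum_p\frac1{1+\mathcal L_0(p)}.$$
Hence
$$m^\chi_{M,\varepsilon}=\frac52\Big(\frac\ell\pi-b_{M,\varepsilon}\Big)-\Big(a_{M,\varepsilon}-\frac12b_{M,\varepsilon}\Big).$$
The first bracket is bounded and tends to an absolute constant, by (2.1) and $b_{M,\varepsilon}=2\int_0^\infty e^{-t}p^\Lambda_t(0)\,dt$. The second is a Riemann sum with terms $O(\langle p\rangle^{-4})$. With $\chi$ normalized to have integral one, it tends to
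$$\frac1{(2\pi)^2}\int_{\mathbb R^2}\Big(\frac{|1-\hat\chi(p)|^2}{|p|^2}-\frac1{1+|p|^2}\Big)dp .$$
By Frullani's formula, replacing $\hat\chi(p)$ by $\hat\chi(sp)$ adds $\frac1{2\pi}\log s$. Apply Theorem 1.1. ∎

### 6.3. Proof of Theorem 1.3

The exponential bound follows from Lemma 3.1(2). Invariance under translations and under the symmetries of the square lattice passes to the limit.

For the rest we use the observables $e^{iF(g)}$ with $g\in C_c^\infty$. Sections 4 and 5 apply to them with $q=0$ and $\psi=g$. In particular, the torus and the box model $\mu_{3Q}$ give them the same value up to $C\varepsilon^\theta$ in $L^1(dm)$.

*(1) Reflection positivity.* In $\mu_{3Q}$, choose a gauge in which $A$ vanishes along the axis $x_1=0$, and condition on $\phi$ there. The two halves of the box are then independent mirror images. So $\mu_{3Q}$ is reflection positive, with $F$ transforming as a pseudoscalar. This passes to $\mu^m$ for almost every $m$, and then to all $m\notin\mathcal M_\lambda$ by continuity.

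*(2) Rotations.* Let $O$ be the rotation with cosine $\frac35$ and sine $\frac45$. Let $2\pi M/\varepsilon$ be an odd multiple of $5$, with $M\asymp\varepsilon^{-2\delta/3}$. Then $\Gamma=2\pi M\,O\mathbb Z^2\subset\varepsilon\mathbb Z^2$. By oddness, the dual lattice of $\Gamma$ misses the boundary of $[-\pi/\varepsilon,\pi/\varepsilon]^2$.

Consider the model on $\varepsilon\mathbb Z^2/\Gamma$. This torus can also be filled with boxes up to area $CML$. So Section 5 compares it with the same box model as $\mu^m_{M,\varepsilon}$.

Section 4 applies to the two lattices $\varepsilon\mathbb Z^2$ and $\varepsilon O\mathbb Z^2$ on $\mathbb R^2/\Gamma$. Indeed, it compares their symbols only through the continuum symbols, which are rotation covariant, and (2.1) is the same for both. The model on the second lattice is $\mu^m_{M,\varepsilon}$ rotated by $O$.

Hence the law of $F$ is $O$-invariant for almost every $m$, and by continuity for all $m\notin\mathcal M_\lambda$. The powers of $O$ are dense in $SO(2)$, and the characteristic functional is $L^2$-continuous. So the law is invariant under all rotations.

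*(3) Mixing.* Let $X_i=e^{iF(g_i)}$ and $X_z=e^{iF(g_1+g_2(\cdot-z))}$, with $|z|$ large. Choose $\varepsilon_0$ so that the corresponding $L$ satisfies $8L\le|z|_\infty\le10L$, and take $M_0\asymp\varepsilon_0^{-2\delta/3}$.

Let $\mu'$ be the wall model with the two boxes $3Q$ and $z+3Q$, the latter moved to the nearest lattice position. It factorizes over the boxes. By Corollary 5.2 and Proposition 5.4 with two balls,
$$\int_I\big|\mu^m_{M_0,\varepsilon_0}(X_z)-\mu^m_{M_0,\varepsilon_0}(X_1)\,\mu^m_{M_0,\varepsilon_0}(X_2)\big|\,dm\le C\varepsilon_0^\theta .$$

At every finer spacing, both supports lie well inside the single box $11Q$. So Sections 4 and 5, with $11Q$ in place of $Q$, give (1.3) and (1.4) for $X_z$ with constants independent of $z$. Alternating these steps from $(M_0,\varepsilon_0)$ yields
$$\int_I\big|\mu^m(X_z)-\mu^m(X_1)\mu^m(X_2)\big|\,dm\le C|z|^{-\theta}.$$
The function $m\mapsto\mu^m(X_z)$ is monotone, and $m\mapsto\mu^m(X_1)\mu^m(X_2)$ is continuous off $\mathcal M_\lambda$. So $\mu^m(X_z)\to\mu^m(X_1)\mu^m(X_2)$ for every $m\notin\mathcal M_\lambda$. The exponentials $e^{iF(g)}$ span a dense subspace of $L^2(\sigma(F))$, and mixing follows. ∎
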